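\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\co}{\mathcal O}
\newcommand{\cd}{\mathcal D}
\newcommand{\gd}{\mathfrak d}
\newcommand{\Mb}{\overline M}
\newcommand{\vep}{\varepsilon}
\newcommand{\odd}{{\rm odd}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Density of class number one]
{A density theorem for real quadratic function fields
of class number one\\ in genus two and three}
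\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F_q$ be a finite field of odd characteristic. We study the ideal class
groups of the real quadratic extensions of $\F_q(t)$ of genus two and three, as
$q$ grows through the primes or through the powers of a fixed prime.
Two theorems are proved. The first says that the degree zero divisor class group
is rarely non-cyclic at any large prime. The second, which follows from it,
gives the distribution of the whole odd part of the ideal class group.
In particular, for large $q$ more than $74\%$ of the fields of prime
discriminant have class number one. We also obtain the mean value of their
regulators.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a power of an odd prime $p$, and let $D\in\F_q[t]$ be monic and
squarefree of degree $2g+2$. Then $\F_q(t,\sqrt D)$ is a real quadratic function
field of genus $g$. We write $\Cl(D)$, $h(D)$ and $R(D)$ for the ideal class
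group, the class number and the regulator of $\F_q[t,\sqrt D]$. The order of the
degree zero divisor class group is the product $h(D)R(D)$. The purpose of this
paper is to separate the two factors when $g=2$ or $3$ and $q$ is large.

The general statement is Theorem \ref{thm:main}, of which the following is a
special case. The numbers $\mu_\ell(0)$ are random matrix probabilities
depending on $g$ and $q$; see Definition \ref{def:mu}.

\begin{thm}\label{thm:intro}
Let $g=2$ or $3$, and let $q\to\infty$ through the primes, or through the powers
of a fixed odd prime. The proportion of monic irreducible $D\in\F_q[t]$ of degree
$2g+2$ with $h(D)=1$ is $\prod_{\ell\ne2}\mu_\ell(0)+o(1)$, and
\[
\prod_{\ell\neq2}\mu_\ell(0)\ \geq\
\prod_{\ell\ne2}\Bigl(1-\frac1{\ell(\ell-1)}\Bigr)=0.7479\ldots .
\]
\end{thm}

Questions of this type go back to Gauss. His mean value formula for the class
number times the regulator was proved by Siegel. Its analogue is due to Hoffstein
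and Rosen \cite{HR} over $\F_q(t)$, and to Taniguchi \cite{Ta} over any function
field of odd characteristic. Much less is known about the class number alone.
Gauss expected class number one to be frequent among real quadratic fields, and
Cohen and Lenstra \cite{CL} predicted the proportion $75.446\ldots\%$ for prime
discriminants.

For function fields, Friedman and Washington \cite{FW} explained the
Cohen--Lenstra heuristics by random matrices. Achter \cite{Ac1}, \cite{Ac2}
proved results of this kind for fixed $g$ and large $q$.
Ellenberg, Venkatesh and Westerland \cite{EVW}, and Landesman and Levy \cite{LL},
treated growing $g$. These theorems concern a fixed finite set of primes
$\ell$. The condition $h(D)=1$ involves all $\ell$ up to about $q^g$, and most of
these are beyond the range of the Chebotarev theorem. In genus one the groups of
points of elliptic curves can be counted explicitly; see Schmidt \cite{Sc} and
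Friesen \cite{Fr} for real quadratic fields, and Vl\u adu\c t \cite{Vl} for
cyclicity. For Jacobians of genus two, heuristics involving all primes are given
in \cite{CFHS}. As far as we know, a positive density of class number one has not
been proved before in any genus greater than one.

The main step is to show that the group of rational points of the Jacobian is
rarely non-cyclic at a large prime $\ell$ (Theorem \ref{thm:tail}). For
$\ell>q^{5/14}$ we count all principally polarized abelian varieties with this
property, by local densities as in \cite{AAGG} and \cite{MY}. In genus three the
hyperelliptic Jacobians form only a divisor in the moduli space, and this count
gives nothing for $\ell<q^{1/3}$. On the other hand, the Lang--Weil estimate for
the cover defined by a point of order $\ell$ reaches only $\ell=q^{1/10}$. We close the gap by bounding the
low Betti numbers of a compactified dihedral Hurwitz space. For this we restrict
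cohomology to the boundary, following Arbarello and Cornalba \cite{AC}, and use a
theorem of Weissauer on Siegel threefolds.

We do not settle Gauss' problem over a fixed constant field. The case $g\ge4$
also remains open, because there our two ranges of $\ell$ no longer meet.

The plan is as follows. Section \ref{sec:nt} fixes the notation. In Section
\ref{sec:bf} we pass to binary forms, let the infinite place vary, and treat a
fixed set of primes. Section \ref{sec:h} contains the bounds for Betti numbers.
Section \ref{sec:l} gives the local theory and its application to isogeny
classes. In Section \ref{sec:d} we combine these results by a filtering process
in the manner of Datskovsky and Wright \cite{DW}.

\section{Notation}\label{sec:nt}

Unless otherwise stated, $g\in\{2,3\}$ and $n=2g+2$. The letter $\ell$ denotes a
prime. Implied constants may depend on $\vep>0$ and on the quantities shown as
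subscripts, but never on $q$ or $\ell$. For a finite abelian group $G$, we write
$G_\ell$ and $G_\odd$ for its $\ell$-part and its odd part.

Let $\cd$ be the set of monic squarefree polynomials of degree $n$ over $\F_q$.
For a partition $\tau$ of $n$, let $\cd_\tau$ consist of those whose irreducible
factors have degrees $\tau$.

Let $V$ be the variety of binary forms of degree $n$ with non-zero discriminant.
For $f\in V(\F_q)$ we denote by $C_f$ the curve $y^2=f$, by $\iota$ its
hyperelliptic involution, and by $J_f$ its Jacobian. Let $\tau(f)$ be the cycle
type of Frobenius on the roots of $f$, and put
\[
G_f=J_f(\F_q),\qquad r_\ell(f)=\dim_{\F_\ell}G_f/\ell G_f .
\]
The symbols $\E$ and $\PP$ mean average and probability over $f\in V(\F_q)$.
If $C_f$ is the curve $y^2=D$ and $\infty_\pm$ are its points at infinity, then
\begin{equation}\label{eq:cl}
\Cl(D)=G_f/\langle\infty_+-\infty_-\rangle ,
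\end{equation}
and $R(D)$ is the order of $\infty_+-\infty_-$.

\begin{defn}\label{def:mu}
Let $\ell$ be odd. If $\ell\ne p$, put $\Lambda=\Z_\ell^{2g}$ and take $\gamma$
at random in the coset of $Sp_{2g}(\Z_\ell)$ consisting of the similitudes with
multiplier $q$. If $\ell=p$, put $\Lambda=\Z_p^g$ and take $\gamma$ at random in
$GL_g(\Z_p)$. Take $v\in\Lambda$ at random, independently of $\gamma$. All choices
are made with the invariant probability measures. We denote by $\mu_\ell$ the
distribution of
\[
\Lambda/\bigl((\gamma-1)\Lambda+\Z_\ell v\bigr).
\]
For an abelian group $A$ of odd order we put
$\mu(A)=\prod_{\ell\ne2}\mu_\ell(A_\ell)$.
\end{defn}

\begin{lem}\label{lem:mu}
We have $\mu_\ell(0)\ge1-1/(\ell(\ell-1))$. Moreover, $\mu$ is a probability
measure, and for each $\vep>0$ there is a finite set of groups, independent of
$q$, of measure at least $1-\vep$.
\end{lem}

\begin{proof}
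The groups $Sp_{2g}(\Z_\ell)$ and $GL_g(\Z_p)$ act transitively on the surjections
$\Lambda\to\Z/\ell^k$. Hence $\gamma$ fixes one such surjection on average. A
given surjection kills $v$ with probability $\ell^{-k}$. So the quotient in
Definition \ref{def:mu} maps onto $\Z/\ell^k$ with probability at most
$1/(\ell^k\varphi(\ell^k))$. Since it has at most $2g$ generators, all the
assertions follow.
\end{proof}

\section{The space of binary forms}\label{sec:bf}

\subsection{Variation of the infinite place}

Let $A$ be an abelian group of odd order. For a finite abelian group $G$, let
$w_{A,\ell}(G)$ be the proportion of $x\in G_\ell$ with
$G_\ell/\langle x\rangle\cong A_\ell$. Put $w_A(G)=\prod_{\ell\ne2}w_{A,\ell}(G)$.

\begin{prop}\label{prop:move}
We have
\[
\frac{\#\{D\in\cd_\tau\mid \Cl(D)_\odd\cong A\}}{\#\cd}
=\E\bigl(1_{\tau(f)=\tau}\,w_A(G_f)\bigr)+O_A(q^{-1/2+\vep}).
\]
\end{prop}

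\begin{proof}
Consider the triples $(f,\gamma,y)\in V(\F_q)\times GL_2(\F_q)\times\F_q^\times$
with $y^2=(f\circ\gamma)(1,0)$. Such a triple determines
$D=y^{-2}(f\circ\gamma)(t,1)\in\cd_{\tau(f)}$, and a point $P\in C_f(\F_q)$ with
$P\ne\iota P$ which corresponds to $\infty_+$. Each $D$ comes from
$(q-1)\#GL_2(\F_q)$ triples. Each pair $(f,P)$ comes from $(q-1)(q^2-q)$ triples.
Thus we may average over the pairs $(f,P)$ instead of over $D$. Every $f$ has
$q+O(q^{1/2})$ such points $P$.

Fix $f$, and put $x_P=[P-\iota P]\in G_f$. Let $e$ be a divisor of degree one.
For a non-trivial character $\chi$ of $G_f$ of odd order, $\chi(x_P)$ is a
constant multiple of $\chi^2(P-e)$. The Riemann hypothesis for $L(s,\chi^2)$
therefore gives $\sum_P\chi(x_P)\ll q^{1/2}$.

Expand the indicator of the condition $(G_f/\langle x\rangle)_\ell\cong A_\ell$
in characters of $(G_f)_\ell$. If $\ell\nmid\#A$, this function is constant, or
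it is the indicator of the complement of a subgroup. So its Fourier coefficients
have absolute sum at most $2$. If $\ell\mid\#A$, it depends only on $x$ modulo
$(\ell\#A_\ell)G_f$, and the absolute sum is $O_A(1)$. Since $\#G_f\ll q^g$, the
product over all odd $\ell$ has Fourier coefficients with absolute sum
$O_A(q^\vep)$. Its constant term is $w_A(G_f)$. Now use \eqref{eq:cl}.
\end{proof}

\subsection{Equidistribution for a fixed modulus}

\begin{prop}\label{prop:eq}
Fix an odd integer $m$.
\begin{enumerate}[\rm(i)]
\item Let $q\to\infty$ through odd prime powers prime to $m$. Then the action of
Frobenius on the roots of $f$ and on $J_f[m]$ is equidistributed, up to
conjugacy, in the product of $S_n$ and the coset of $Sp_{2g}(\Z/m)$ with
multiplier $q$.
\item Fix also $p\nmid m$ and $k\ge1$, and let $q\to\infty$ through the powers of
$p$. Then the same holds jointly with the action on
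$J_f[p^k](\overline\F_q)$ for ordinary $J_f$, with the additional factor
$GL_g(\Z/p^k)$.
\item $\PP(J_f\text{ is not ordinary})\ll p/q$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\ell\nmid2p$ the geometric $\ell$-adic monodromy group of the family is
$Sp_{2g}(\Z_\ell)$. The $p$-adic one, on the ordinary locus, is $GL_g(\Z_p)$.
Both facts are in \cite[\S5]{AP}. The only simple quotient of $S_n$ has order
two, and that of $Sp_{2g}(\Z/\ell^k)$ is $PSp_{2g}(\F_\ell)$. By Goursat's lemma
the joint monodromy group in (i) is $S_n\times Sp_{2g}(\Z/m)$. The cover is
defined over $\Z[1/2m]$, so (i) follows from the Chebotarev theorem
\cite[Theorem 9.7.13]{KS}.

Let $W(f)=(c_{pi-j})_{1\le i,j\le g}$ be the Hasse--Witt matrix, where
$f(t,1)^{(p-1)/2}=\sum c_it^i$. Suppose for a moment that $f=u^2$, with $u(t,1)$
squarefree of degree $g+1$. Then $W(f)$ describes the Cartier operator on the
forms $t^{j-1}dt/u$, $1\le j\le g$. These forms have simple poles and are
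determined by their residues. The Cartier operator takes $p$-th roots of
residues, so $\det W(u^2)\neq0$. Thus $\det W$ is a non-zero polynomial of degree
$O(p)$, which proves (iii).

It also follows that $\det W$ does not vanish identically on the discriminant
hypersurface, which is irreducible. Hence the $GL_g(\F_p)$-cover is unramified at
the generic point of this hypersurface. The sign character of $S_n$ is ramified
there. A common simple quotient of $GL_g(\Z/p^k)$ and $S_n\times Sp_{2g}(\Z/m)$
must have order two, and it factors through $GL_g(\F_p)$. So Goursat's lemma
again gives the full product, and (ii) follows.
\end{proof}

\begin{cor}\label{cor:irr}
As $q\to\infty$ through odd prime powers, the characteristic polynomial of
Frobenius on $J_f$ is irreducible with probability $1-o(1)$.
\end{cor}

\begin{proof}
This is the argument of Chavdarov \cite{Ch}. For large $\ell$, the elements with
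irreducible characteristic polynomial have proportion bounded away from zero in
every coset of $Sp_{2g}(\F_\ell)$ in $GSp_{2g}(\F_\ell)$ \cite[\S3]{Ch}. Apply
Proposition \ref{prop:eq}(i) to a product of many large primes, leaving out $p$
if it is among them.
\end{proof}

\section{The dihedral Hurwitz space}\label{sec:h}

In this section $\ell$ is odd. Until \S\ref{subsec:mv} we work over $\C$, with
rational cohomology, and we also allow $g=1$ in the definitions.

\subsection{Restriction to the boundary}

Let $C$ be the double cover of the sphere branched at $n=2g+2$ points, and put
\[
H=H_1(C,\F_\ell),\qquad \Omega=H/\{\pm1\}.
\]
The pure mapping class group $\pi_1(M_{0,n})$ acts on $\Omega$. We denote by
$X_g$ the normalization of $\Mb_{0,n}$ in the corresponding cover of $M_{0,n}$.
The image of $\pi_1(M_{0,n})$ in $Sp_{2g}(\Z)/\{\pm1\}$ is the congruence
subgroup of level two \cite{ACa}. Hence $X_g$ has two components, one of which
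is the copy of $\Mb_{0,n}$ given by $0\in\Omega$. Our aim is the following.

\begin{thm}\label{thm:betti}
For $g=2,3$ we have
\[
b_0(X_g)=2,\quad b_1(X_g)=0,\quad b_2(X_g)\ll\ell^3,\quad b_3(X_g)\ll\ell^5,
\]
and $b_i(X_g)\ll\ell^{2g}$ for all $i$.
\end{thm}

For an open stratum $S$ of $\Mb_{0,n}$, let $I_S$ be the group generated by the
Dehn twists about the curves which are pinched on $S$. Over $S$, the space $X_g$
is a covering with fiber $\Omega/I_S$. Its compactly supported cohomology
therefore has total dimension $O(\#(\Omega/I_S))$. Summing over the strata gives
the last assertion of the theorem. In the same way, the normalization of
$\Mb_{0,k}$, $k\leq8$, in any cover of $M_{0,k}$ of degree $d$ has Betti numbers
$O(d)$.

The boundary of $\Mb_{0,n}$ has normal crossings. So $X_g$ is locally the
quotient of a polydisc by a finite diagonal group. The same is true of the
reduced preimage $X_\Delta$ of a boundary divisor $\Delta$. In particular these
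varieties are normal and their cohomology is pure. The next lemma is the method
of \cite{AC}.

\begin{lem}\label{lem:ker}
Let $\Sigma$ be a set of boundary divisors. The kernel of
$H^i(X_g)\to\bigoplus_{\Delta\in\Sigma}H^i(X_\Delta)$ has dimension
$\ll\sum_S\#(\Omega/I_S)$. Here $S$ runs over the strata of dimension at most $i$
which lie in no member of $\Sigma$.
\end{lem}

\begin{proof}
Let $Z$ be the union of the $X_\Delta$, $\Delta\in\Sigma$. A class in the kernel
restricts to an element of $W_{i-1}H^i(Z)$ \cite[8.2.5]{De}. Since $H^i(X_g)$ is
pure of weight $i$, this restriction is zero. So the class comes from
$H_c^i(X_g\setminus Z)$. Every open stratum $S$ is smooth and affine, so a finite
covering of it has $H^i_c=0$ when $\dim S>i$.
\end{proof}

A boundary divisor corresponds to a curve which separates $a$ of the points from
the other $n-a$. We say that it has type $(a,n-a)$, and call it even or odd
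according to the parity of $a$. We recall how the twists act.

The twist about an even curve acts by the transvection
$x\mapsto x+2\langle x,v\rangle v$, where $v\ne0$ is the class of a component of
its preimage in $C$. A transvection has at most $2\ell^{k-1}$ orbits on
$\F_\ell^k$. Hence
\begin{equation}\label{eq:even}
\#(\Omega/I_S)\le2\ell^{2g-1}\qquad\text{if $S$ lies in an even divisor.}
\end{equation}

An odd curve lifts to a curve which cuts $C$ into pieces of genera $g'$ and
$g''$. The twist acts by $\pm(-1,1)$ on the resulting decomposition
$H=H'\oplus H''$. So it has order at most two on $\Omega$, and its set of orbits is
$(H'/\{\pm1\})\times(H''/\{\pm1\})$. Therefore
\begin{equation}\label{eq:odd}
X_\Delta\cong X_{g'}\times X_{g''}\qquad\text{if $\Delta$ is odd.}
\end{equation}

\begin{lem}\label{lem:b1}
$b_1(X_g)=0$ for $g\ge2$.
\end{lem}

\begin{proof}
Let $\Pi\subset\pi_1(M_{0,n})$ be the stabilizer of a point of $\Omega$. A class
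in $H^1$ of the corresponding component is determined by a homomorphism
$\Pi\to\Q$. This homomorphism kills every power of a Dehn twist which lies in
$\Pi$. By the theorem of Brendle, Margalit and Putman \cite{BMP}, the
hyperelliptic Torelli group is generated by the twists about symmetric separating
curves. That is, the kernel of $\Pi\to Sp_{2g}(\Z)/\{\pm1\}$ is generated by the
squares of the twists about odd curves. So the homomorphism factors through a
subgroup of finite index in $Sp_{2g}(\Z)/\{\pm1\}$. It vanishes by Kazhdan's
property (T).
\end{proof}

\subsection{Genus two}

The non-trivial component of $X_1$ is the modular curve of
$\Gamma(2)\cap\Gamma_1(\ell)$. This group is conjugate to
$\Gamma_0(4)\cap\Gamma_1(\ell)$. Hence $H^1(X_1)$ is a Hodge substructure of
$H^1(J)$, where $J=J_1(4\ell)$.

\begin{lem}\label{lem:end}
The rank of $\End(J_\C)$ is $O(\ell^3)$.
\end{lem}

\begin{proof}
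The $2$-adic Tate module of $J$, tensored with $\overline\Q_2$, is a sum of the
representations $\rho_\phi$ attached to the newforms $\phi$ of weight two and
level dividing $4\ell$. There are $O(\ell^2)$ such forms, and each occurs $O(1)$
times. Let $E/\Q$ be a finite Galois extension over which all endomorphisms are
defined. It is enough to count the pairs $(\phi,\phi')$ for which the
restrictions of $\rho_\phi$ and $\rho_{\phi'}$ to $E$ have a common constituent.

Suppose that $\phi$ has no complex multiplication. Then its restriction is
irreducible \cite{Ri}, so $\rho_{\phi'}\cong\rho_\phi\otimes\chi$ for a character
$\chi$ of finite order, unramified outside $2\ell$. Taking determinants shows that
$\chi^2$ has conductor dividing $4\ell$. This leaves $O(\ell)$ choices of $\phi'$
for each $\phi$.

A form with complex multiplication comes from a Hecke character of conductor
$\mathfrak m$ of an imaginary quadratic field of discriminant $d$, where
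$|d|N\mathfrak m$ divides $4\ell$. There are $O(1)$ pairs $(d,\mathfrak m)$, and
each ray class group has order $O(\ell)$. So there are $O(\ell^2)$ pairs of such
forms.
\end{proof}

We call a polarizable rational Hodge structure of weight two \emph{maximal} if
its $(1,1)$-part is spanned by rational classes. This property passes to
substructures, quotients and direct sums. We use the following theorem of
Weissauer \cite{We1}, \cite{We2}; see also \cite[\S4]{HH}.

\begin{thm}[Weissauer]\label{thm:w}
Let $Y$ be the quotient of the Siegel upper half space of degree two by a neat
congruence subgroup of $Sp_4(\Z)$. Then $H^2(Y)$ is pure of weight two and is
maximal.
\end{thm}

\begin{prop}\label{prop:g2}
$b_2(X_2)\ll\ell^3$.
\end{prop}

\begin{proof}
We first show that $H^2(X_2)$ is maximal. The Torelli map identifies $M_{0,6}$
with an open subset of the Siegel threefold of level two. So each component $X$
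of $X_2$ is rationally dominated by the Siegel threefold $Y$ of level $4\ell$.
Choose a smooth projective $\widetilde Y$, birational to $Y$, which maps onto
$X$. Let $U$ be a common open subset of $Y$ and $\widetilde Y$. The map
$H^2(\widetilde Y)\to H^2(U)$ has image $W_2H^2(U)$, and its kernel is spanned by
divisor classes. Using a smooth compactification of $Y$, we see that $W_2H^2(U)$
is also the image of $H^2(Y)$. By Theorem \ref{thm:w}, $H^2(\widetilde Y)$ is
maximal. So is its substructure $H^2(X)$.

By Lemma \ref{lem:ker} and \eqref{eq:even}, the classes in $H^2(X_2)$ which
vanish over all odd divisors form a space of dimension $O(\ell^3)$. In view of
\eqref{eq:odd}, it remains to show that a maximal substructure $N$ of
$H^1(J)\otimes H^1(J)$ has dimension $O(\ell^3)$.

Write $N=N_+\oplus N_-$ over $\Q$, where $N_+$ has type $(1,1)$ and $N_-$ has no
$(1,1)$-part. The polarization identifies $H^1(J)\otimes H^1(J)$ with the space of
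linear endomorphisms of $H_1(J,\Q)$. The elements of $N_+$ commute with the
complex structure, so they belong to $\End(J_\C)\otimes\Q$. The elements of $N_-$
anticommute with it. Since $J$ is defined over $\Q$, we can compose them with
complex conjugation on $J(\C)$. This embeds $N_-$ in $\End(J_\C)\otimes\Q$ as
well. Now apply Lemma \ref{lem:end}.
\end{proof}

\subsection{Genus three}

Let $\Delta=\Mb_{0,5}\times\Mb_{0,5}$ be a divisor of type $(4,4)$ in
$\Mb_{0,8}$. Let $\Omega_\Delta$ be the set of orbits of its twist on $\Omega$.
Denote by $\Gamma'$ and $\Gamma''$ the images of the two factors of
$\pi_1(M_{0,5})^2$ in the symmetric group of $\Omega_\Delta$. Let $Y'$ and $Y''$
be the normalizations of $\Mb_{0,5}$ in the corresponding Galois covers. Then
\[
X_\Delta=(Y'\times Y''\times\Omega_\Delta)/(\Gamma'\times\Gamma'').
\]
So $H^2(X_\Delta)=K^{2,0}\oplus K^{1,1}\oplus K^{0,2}$, where
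\[
K^{a,b}=\bigl(H^a(Y')\otimes H^b(Y'')\otimes\Q[\Omega_\Delta]\bigr)^{\Gamma'\times\Gamma''}.
\]

\begin{lem}\label{lem:44}
\begin{enumerate}[\rm(i)]
\item $K^{2,0}$ and $K^{0,2}$ have dimension $O(\ell^3)$.
\item If a class in $H^2(X_3)$ vanishes over all odd divisors, then its component
in $K^{1,1}$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The space $K^{2,0}$ is $H^2$ of the normalization of $\Mb_{0,5}$ in a cover
with fiber $\Omega_\Delta/\Gamma''$. Take three of the four points on the second
side. The twists about two adjacent pairs of them generate $SL(H_0)$ for a
hyperbolic plane $H_0\subset H$, and they act trivially on $H_0^\perp$. The twist
of $\Delta$ is a transvection along a vector of $H_0^\perp$. Hence
$\#(\Omega_\Delta/\Gamma'')\le2\cdot2\ell^3$. The same applies to $K^{0,2}$.

(ii) On the first factor, consider the map $\Mb_{0,5}\to\Mb_{0,4}$ which forgets
the node. It has four tautological sections. If $s$ is one of them, then
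$s\times\Mb_{0,5}$ lies in an odd divisor of $\Mb_{0,8}$. Let $Z\subset Y'$ be the
preimage of $s$. The pullback of our class to each copy of $Y'\times Y''$ vanishes
on $Z\times Y''$. So it suffices to prove that $H^1(Y')\to H^1(Z)$ is injective.

Let $Y'\to B\to\Mb_{0,4}$ be the Stein factorization. A general fiber $F$ of
$Y'\to B$ is a Galois cover of the line, branched at most at $0,1,\infty,\lambda$.
The ramification indices are at most two, since odd twists have order at most two
on $\Omega$. By the Riemann--Hurwitz formula, either $F$ is rational, or $F$ has
genus one and all four indices equal two. In the second case $F$ is isogenous to
the Legendre curve $E_\lambda$, because their normalized fiber product is
\'etale over both.

An abelian variety contains no rational curves, and only countably many isogeny
classes of elliptic curves. Hence the Albanese map of a resolution of $Y'$
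contracts the general fiber, and $H^1(Y')=H^1(B)$. Since $Z$ maps onto $B$, this
space injects into $H^1(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Only $b_2(X_3)$ and $b_3(X_3)$ are left. For odd $\Delta$ we have
$X_\Delta=X_1\times X_2$. Lemma \ref{lem:b1}, Proposition \ref{prop:g2} and the
K\"unneth formula give
\[
b_2(X_\Delta)\ll\ell^3,\qquad b_3(X_\Delta)\ll\ell^4+\ell^2\cdot\ell^3 .
\]
Apply Lemma \ref{lem:ker} to the set of odd divisors, and use \eqref{eq:even}.
We obtain $b_3(X_3)\ll\ell^5$.

Next let $\Sigma$ consist of the odd divisors and those of type $(4,4)$. By the
bound for $b_2(X_\Delta)$ and Lemma \ref{lem:44}, the classes which vanish over
all members of $\Sigma$ have codimension $O(\ell^3)$ in $H^2(X_3)$. Let $S$ be a
stratum of dimension at most two which lies in no member of $\Sigma$. Then at
least three curves are pinched on $S$, all of type $(2,6)$. Three such curves
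enclose disjoint pairs of points. Their classes $v_1,v_2,v_3$ form one half of a
symplectic basis of $H$. The three transvections act on three mutually orthogonal
planes, so $\#(\Omega/I_S)\le(2\ell)^3$. Lemma \ref{lem:ker} now gives
$b_2(X_3)\ll\ell^3$.
\end{proof}

\subsection{The mean value of the $\ell$-torsion}\label{subsec:mv}

\begin{prop}\label{prop:mv}
For all $\ell\nmid2p$,
\[
\E\bigl(\ell^{r_\ell(f)}-1\bigr)\ll
1+\frac{\ell^3}{q}+\frac{\ell^5}{q^{3/2}}+\frac{\ell^6}{q^2}.
\]
\end{prop}

\begin{proof}
Consider the stack of connected balanced twisted covers of stable $n$-pointed
curves of genus zero, with group $\Z/\ell\rtimes\{\pm1\}$ and with reflections as
inertia at the marked points. It is a smooth proper Deligne--Mumford stack over
$\Z[1/2\ell]$, and its coarse space $X$ is finite over $\Mb_{0,n}$ \cite{ACV}. The
group $S_n$ acts on it. Restricting a cover to the hyperelliptic curve $C$
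identifies the fiber over a geometric point of $M_{0,n}$ with
$(H^1(C,\Z/\ell)\setminus\{0\})/\{\pm1\}$. Thus $X_\C$ is the non-trivial
component of $X_g$.

By smooth and proper base change, $X_{\overline\F_q}$ has the same Betti numbers
as $X_\C$. Let $\sigma\in S_n$, and let ${\rm Fr}$ be the $q$-power Frobenius. The
trace formula, Deligne's bounds and Poincar\'e duality show that
$\sigma^{-1}{\rm Fr}$ has at most
\[
q^{n-3}\sum_ib_i(X_g)q^{-i/2}
\]
fixed points on $X(\overline\F_q)$.

A form $f\in V(\F_q)$ with an ordering of its roots gives a permutation $\sigma$
and a point $x\in M_{0,n}(\overline\F_q)$ fixed by $\sigma^{-1}{\rm Fr}$. The pair
$(\sigma,x)$ determines these data up to $PGL_2(\F_q)\times\F_q^\times$, a group
of order less than $q^4$. Frobenius fixes $\ell^{r_\ell(f)}$ elements of
$H^1(C_{f,\overline\F_q},\Z/\ell)$. So at least $(\ell^{r_\ell(f)}-1)/2$ fixed
points lie over $x$. Since $\#V(\F_q)\gg q^{n+1}$, we obtain
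$\E(\ell^{r_\ell(f)}-1)\ll\sum_ib_i(X_g)q^{-i/2}$. Now apply Theorem
\ref{thm:betti}.
\end{proof}

\section{Local theory}\label{sec:l}

In this section we fix an isogeny class of $g$-dimensional abelian varieties over
$\F_q$ whose characteristic polynomial $P$ is irreducible. We assume that the
class is ordinary, or that $q=p>64$. The prime $\ell$ is arbitrary.

Let $\pi$ be a root of $P$, and put $\alpha=\pi+q/\pi$. Then $K=\Q(\pi)$ is a CM
field with real subfield $K^+=\Q(\alpha)$. We write $\co,\co^+$ for their rings of
integers and $d_K,d_{K^+}$ for the absolute values of their discriminants. Let $Q$
be the minimal polynomial of $\alpha$, so that $P(u)=u^gQ(u+q/u)$. Put
\[
\gd=\bigl|\disc(Q)\,N_{K^+/\Q}(\alpha^2-4q)\bigr|,\qquad
i=\frac{[\co:\Z[\pi,\bar\pi]]}{[\co^+:\Z[\alpha]]}.
\]
The ring $\Z[\pi,\bar\pi]$ is free over $\Z[\alpha]$ with basis $1,\pi$. Comparing
discriminants, we find
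\begin{equation}\label{eq:index}
i^2\,\frac{d_K}{d_{K^+}}=\gd\ll q^{g(g+1)/2}.
\end{equation}
We denote the $\ell$-part of $i$ by $i_\ell$.

Let $T$ be the norm one torus of $K/K^+$, and let $T_\ell$ be the maximal compact
subgroup of $T(\Q_\ell)$. Consider the isomorphism classes of polarized
$\ell$-divisible groups over $\F_q$ which come from principally polarized members
of our isogeny class. The automorphism group of such a class $M$ is an open
subgroup $U_M$ of $T_\ell$. We define
\[
m_\ell=\sum_M[T_\ell:U_M].
\]
For $\ell\nmid 2p$, let $m'_\ell$ be the part of this sum in which the group of
$\F_q$-points of $M$ is not cyclic.

\subsection{Local densities}

We need the following result \cite[Theorem A]{CGH}.

\begin{thm}[Cluckers--Glazer--Hendel]\label{thm:cgh}
Let $c:X\to Y$ be a dominant morphism of schemes of finite type over $\Z$, with
$X_\Q$ and $Y_\Q$ smooth and geometrically irreducible. Suppose that $c_\Q$ is
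flat of relative dimension $d$ and that its fibers have rational singularities.
Then for all $\ell$, $k\ge1$ and $y\in Y(\Z/\ell^k)$, with reduction $\bar y$
modulo $\ell$,
\[
\frac{\#c^{-1}(y)}{\ell^{kd}}\ll_c1,\qquad
\frac{\#c^{-1}(y)}{\ell^{kd}}=\frac{\#c^{-1}(\bar y)}{\ell^{d}}+O_c(\ell^{-1}).
\]
\end{thm}

\begin{prop}\label{prop:ml}
For $\ell\neq p$ we have $m_\ell\ll i_\ell$. For $\ell\nmid2p$ we have
$m'_\ell\ll i_\ell/\ell$. For $\ell\nmid p\gd$ we have $m_\ell\le1$.
\end{prop}

\begin{proof}
Let $c:GSp_{2g}\to\A^g\times\mathbb G_m$ send a similitude to its polynomial $Q$
and its multiplier. By Steinberg \cite{St}, in characteristic different from two
this map is flat, with irreducible normal fibers of dimension $d=2g^2$, and it is
smooth exactly at the regular elements. Each fiber is a homogeneous bundle whose
fiber is the unipotent variety of a reductive group. In characteristic zero it
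therefore has rational singularities \cite{He}. So Theorem \ref{thm:cgh} applies.

Put $y=(Q,q)$. A class $M$ gives an orbit of $Sp_{2g}(\Z_\ell)$ on
$c^{-1}(y)(\Z_\ell)$, with stabilizer $U_M$. Different classes give different
orbits. Let
\[
\delta=\lim_{k\to\infty}\ell^{-kd}\#c^{-1}(y\bmod\ell^k).
\]
This is the volume of $c^{-1}(y)(\Z_\ell)$ for the quotient of the standard volume
forms on the source and the target. By Theorem \ref{thm:cgh}, $\delta\ll1$.

On any torus we use the measure $|\bigwedge d\chi_j/\chi_j|_\ell$, where the
$\chi_j$ form a basis of the characters over $\overline\Q_\ell$. The Weyl
discriminant at $y$ is $\gd$, up to sign and a power of $q$. By the Weyl
integration formula (see \cite[\S3]{FLN} or \cite{AAGG}), the orbit of $M$ has
volume
\[
|\gd|_\ell^{1/2}\,\frac{\vol(Sp_{2g}(\Z_\ell))}{\vol(U_M)} .
\]
Here $\vol(Sp_{2g}(\Z_\ell))=\prod_{j\le g}(1-\ell^{-2j})\gg1$. The groups
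$(\co\otimes\Z_\ell)^\times$ and $(\co^+\otimes\Z_\ell)^\times$ have volumes
$\asymp|d_K|_\ell^{1/2}$ and $\asymp|d_{K^+}|_\ell^{1/2}$. The norm map between
them has kernel $T_\ell$, and its cokernel has order at most $2^g$. Hence
$\vol(T_\ell)\ll|d_K/d_{K^+}|_\ell^{1/2}$. Summing over the orbits and using
\eqref{eq:index}, we obtain
\[
m_\ell\ll\delta\,|\gd|_\ell^{-1/2}\vol(T_\ell)\ll\delta\, i_\ell\ll i_\ell .
\]

Now let $\ell$ be odd. A regular element of $GSp_{2g}(\overline\F_\ell)$ has
one-dimensional eigenspaces. So the orbits counted by $m'_\ell$ reduce to points
at which $c$ is not smooth. There are $O(\ell^{d-1})$ such points in
$c^{-1}(\bar y)(\F_\ell)$. By Hensel's lemma, each smooth point contributes exactly
$\ell^{-d}$ to $\delta$. The second estimate of Theorem \ref{thm:cgh} then shows
that the other points together contribute $O(\ell^{-1})$. Hence
$m'_\ell\ll i_\ell/\ell$.

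Finally, if $\ell\nmid p\gd$, then $\Z_\ell[\pi,\bar\pi]$ is \'etale over
$\Z_\ell$. The Tate module is free over it, and the norm is surjective on units.
So there is at most one class $M$, and $U_M=T_\ell$.
\end{proof}

\begin{prop}\label{prop:mp}
$m_p\ll i_p$.
\end{prop}

\begin{proof}
Write $\Z_p[\alpha]=R'\times R''$, where $\alpha$ is a unit in $R'$ and is
topologically nilpotent in $R''$. The polarized $p$-divisible group, the torus and
$i_p$ decompose accordingly. We treat the two factors in turn.

The $R'$-part of the $p$-divisible group is the product of an \'etale group and
its dual. It is determined by an $R'$-lattice in $R'\otimes\Q$, that is, by a
conjugacy class in $GL_r(\Z_p)$ with given characteristic polynomial. Here $r$ is
the rank of $R'$. Let $\co'$ be the maximal order of $R'\otimes\Q$. The proof of
Proposition \ref{prop:ml} applies to the characteristic polynomial map on $GL_r$.
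It bounds this factor of $m_p$ by $O([\co':R'])$. Since $R'[\pi]\cong R'\times R'$,
the corresponding factor of $i_p$ is $[\co':R']$.

If $R''\ne0$, the class is not ordinary, so $q=p>64$. Then
$0<|Q(0)|\le2^gp^{g/2}<p^2$. Therefore the factor of $Q$ which defines $R''$ is an
Eisenstein polynomial, and $R''$ is a discrete valuation ring. Let $\co''$ be the
maximal order containing the quadratic $R''$-order $R''[\pi]$. The corresponding
factor of $i_p$ is $[\co'':R''[\pi]]$.

As $q=p$, the $R''$-part of the Dieudonn\'e module is an $R''[\pi]$-lattice of
rank two over $R''$. It is free of rank one over its multiplier ring $S$. Two
principal polarizations on it differ by a unit of $R''$, and they are isomorphic
if this unit is a square. So each $S$ gives at most two classes. Each class
contributes at most $[\co''^\times:S^\times]\le2[\co'':S]$. The rings $S$ form a
chain between $R''[\pi]$ and $\co''$. Hence the total is $O([\co'':R''[\pi]])$.
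\end{proof}

\subsection{The size of an isogeny class}

The exponent in the next proposition is the one predicted in \cite{ST}.

\begin{prop}\label{prop:iso}
The number of isomorphism classes of principally polarized abelian varieties
$(B,\lambda)$ over $\F_q$ with characteristic polynomial $P$ is
$O(q^{g(g+1)/4+\vep})$. For $\ell\nmid2p$, the number of those with $B(\F_q)_\ell$
non-cyclic is $O(\ell^{-1}q^{g(g+1)/4+\vep})$.
\end{prop}

\begin{proof}
Suppose that $(B,\lambda)$ and $(B',\lambda')$ have isomorphic polarized
$\ell$-divisible groups $M_\ell$ for every $\ell$. By Tate's theorem there is an
isogeny $u:B\to B'$, and $u^*\lambda'=\lambda\circ\xi$ for a totally positive
$\xi\in K^+$. The local isomorphisms show that $\xi$ is everywhere locally a norm
from $K$. So it is a global norm, and we can replace $u$ by a quasi-isogeny with
$\xi=1$. Then $(B',\lambda')$ is determined by an element of
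$T(\Q)\backslash T(\A_f)/\prod_\ell U_{M_\ell}$. Hence the total number is at most
\[
h_T\prod_\ell m_\ell,\qquad
h_T=\#\Bigl(T(\Q)\backslash T(\A_f)/\prod_\ell T_\ell\Bigr).
\]

The group in the definition of $h_T$ maps to the kernel of the norm
$\Cl(K)\to\Cl(K^+)$, and this map has a kernel of order at most $2^g$. By the
relative class number formula,
\[
h_T\ll(d_K/d_{K^+})^{1/2}L(1,\chi_{K/K^+})\ll q^\vep(d_K/d_{K^+})^{1/2}.
\]
Propositions \ref{prop:ml} and \ref{prop:mp} give
$\prod_\ell m_\ell\ll q^\vep i$, because a constant is lost only at the primes
dividing $p\gd$. The first assertion now follows from \eqref{eq:index}. For the
second, replace one factor $m_\ell$ by $m'_\ell$.
\end{proof}

\section{The density theorem}\label{sec:d}

\subsection{The non-cyclic primes}

\begin{thm}\label{thm:tail}
Let $g=2$ or $3$, and let $q\to\infty$ through odd prime powers. For $z\ge2$,
\[
\limsup_{q\to\infty}\
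\PP\bigl(r_\ell(f)\ge2\text{ for some }\ell>z,\ \ell\ne p\bigr)\ll\frac1z .
\]
If $q$ runs through the primes, the condition $\ell\ne p$ may be omitted.
\end{thm}

\begin{proof}
Put $L=q^{5/14}$. By Proposition \ref{prop:mv},
\begin{equation}\label{eq:med}
\sum_{\substack{z<\ell\le L\\ \ell\ne p}}\frac{\E(\ell^{r_\ell(f)}-1)}{\ell^2}
\ll\frac1z+\frac{L^2}{q}+\frac{L^4}{q^{3/2}}+\frac{L^5}{q^2}
\ll\frac1z+q^{-1/14}.
\end{equation}
This takes care of the primes $\ell\le L$.

We turn to $\ell>L$. By Corollary \ref{cor:irr} and Proposition
\ref{prop:eq}(iii), we may assume that the isogeny class of $J_f$ satisfies the
hypotheses of Section \ref{sec:l}. By Torelli's theorem, a principally polarized
abelian variety over $\F_q$ is isomorphic to $J_f$ for $O(q^4)$ forms $f$. So a
set of $N$ such varieties has probability $O(Nq^{1-2g})$.

Write $Q=x^g+a_1x^{g-1}+\dots+a_g$, so that $a_j\ll q^{j/2}$. There are
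$O(q^{g(g+1)/4})$ possible polynomials. If $\ell\ne p$ and $r_\ell(f)\ge2$, then
$\ell^2\mid P(1)$ and $\ell\mid P'(1)$. That is,
\begin{equation}\label{eq:cong}
\ell^2\mid Q(q+1),\qquad \ell\mid(q-1)Q'(q+1).
\end{equation}

Let $g=2$. For each $Q$, only $O(1)$ primes $\ell>L$ divide $Q(q+1)$. By
Proposition \ref{prop:iso}, the probability in question is $O(q^\vep/L)$.

Let $g=3$, and let $W_\ell$ be the number of $Q$ satisfying \eqref{eq:cong}. Only
the primes $\ell\ll q^{3/2}$ occur. If $\ell\nmid q-1$, then $a_1$ determines
$a_2$ modulo $\ell$, and $a_1,a_2$ determine $a_3$ modulo $\ell^2$. Hence
\[
W_\ell\ll q^{1/2}\Bigl(\frac q\ell+1\Bigr)\Bigl(\frac{q^{3/2}}{\ell^2}+1\Bigr).
\]
At most two primes $\ell>L$ divide $q-1$. For these,
$W_\ell\ll q^{3/2}(q^{3/2}\ell^{-2}+1)$. Altogether,
\[
\sum_{\ell>L}\frac{W_\ell}\ell\ll
\frac{q^3}{L^3}+\frac{q^2}{L^2}+\frac{q^{3/2}}{L}+q^{1/2}\log q\ll q^{2-1/14}.
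\]
By Proposition \ref{prop:iso}, the probability is
\[
\ll q^{-5}\cdot q^{3+\vep}\cdot q^{2-1/14}=q^{-1/14+\vep}.
\]

Finally, suppose that $\ell=p=q$ and $r_p(f)\geq2$. Then $Q(q+1)$ is a multiple
of $q^2$, and it equals $q^g+O(q^{g-1/2})$. If $g=2$, this leaves $O(1)$
polynomials $Q$. If $g=3$, there are $O(q^{1/2})$ possible values of $Q(q+1)$.
Each allows $O(1)$ choices of $a_1$ and then $O(q^{1/2})$ choices of $a_2$. So
there are $O(q)$ polynomials. In both cases Proposition \ref{prop:iso} bounds the
probability by $O(q^{-1+\vep})$.
\end{proof}

\subsection{The filtering process}

For the rest of the paper, $q\to\infty$ through the primes or through the powers
of a fixed odd prime.

\begin{prop}\label{prop:filter}
For a partition $\tau$ of $n$ and an abelian group $A$ of odd order,
\[
\E\bigl(1_{\tau(f)=\tau}\,w_A(G_f)\bigr)=c_\tau\,\mu(A)+o(1),
\]
where $c_\tau$ is the proportion of elements of $S_n$ with cycle type $\tau$.
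\end{prop}

\begin{proof}
Take $z>\#A$. If the characteristic is fixed, take also $z>p$. Put
\[
w_A^z=\prod_{2<\ell\le z}w_{A,\ell}.
\]
The value $w_A^z(G)$ depends only on $G/mG$, where
$m=\#A\prod_{2<\ell\le z}\ell$. The group $(G_f)_\ell$ is the cokernel of
Frobenius minus one on the Tate module; for $\ell=p$ we mean the \'etale Tate
module. So Proposition \ref{prop:eq} and Lemma \ref{lem:mu} give, for fixed $z$,
\[
\E\bigl(1_{\tau(f)=\tau}\,w^z_A(G_f)\bigr)
=c_\tau\prod_{2<\ell\le z}\mu_\ell(A_\ell)+o(1)
=c_\tau\mu(A)+O(1/z)+o(1).
\]

For $\ell>z$, the factor $w_{A,\ell}(G_f)$ is $1$, $1-1/\ell$ or $0$, according as
$r_\ell(f)$ is $0$, $1$ or at least $2$. Therefore
\[
0\le w_A^z(G_f)-w_A(G_f)\le
1_{\{r_\ell(f)\ge2\text{ for some }\ell>z\}}
+\sum_{\substack{\ell>z\\ r_\ell(f)\ge1}}\frac1\ell .
\]
The first term on the right has mean $O(1/z)+o(1)$ by Theorem \ref{thm:tail}. In
the sum, the primes $\ell\le L$ have mean contribution $O(1/z)+o(1)$ by
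\eqref{eq:med}. The primes $\ell>L$ contribute $O(1/L)$ for every $f$. We now let
$z\to\infty$.
\end{proof}

\subsection{Main results}

\begin{thm}\label{thm:main}
Let $g=2$ or $3$, and let $\tau$ be a partition of $2g+2$. Let $q\to\infty$ through
the primes or through the powers of a fixed odd prime. Then
\[
\sum_A\left|
\frac{\#\{D\in\cd_\tau\mid\Cl(D)_\odd\cong A\}}{\#\cd_\tau}-\mu(A)
\right|\longrightarrow0,
\]
where $A$ runs over the isomorphism classes of abelian groups of odd order.
\end{thm}

\begin{proof}
We have $\#\cd_\tau/\#\cd\to c_\tau$. So each term tends to zero by Propositions
\ref{prop:move} and \ref{prop:filter}. Both distributions have total mass one.
By Lemma \ref{lem:mu}, all but $\vep$ of the mass of $\mu$ lies on a finite set
independent of $q$. The theorem follows.
\end{proof}

The even part is governed by genus theory \cite{Ar}. The unramified quadratic
extensions of $\F_q(t,\sqrt D)$ in which $\infty_\pm$ split are obtained by
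adjoining $\sqrt{D_1}$, where $D_1\neq1,D$ is a monic divisor of $D$ of even
degree. Thus $h(D)$ is odd if and only if $D$ is irreducible, or is a product of
two irreducible polynomials of odd degree. Taking $\tau=(2g+2)$ and $A=0$, and
using Lemma \ref{lem:mu}, we obtain Theorem \ref{thm:intro}. Adding the $c_\tau$
over all types with odd class number gives the density among all discriminants.

\begin{cor}
The proportion of $D\in\cd$ for which $\F_q[t,\sqrt D]$ is a principal ideal domain
is $\kappa_g\mu(0)+o(1)$, where
\[
\kappa_2=\frac16+\frac15+\frac1{18}=\frac{19}{45},\qquad
\kappa_3=\frac18+\frac17+\frac1{15}=\frac{281}{840}.
\]
\end{cor}

Finally, $h(D)R(D)=q^g(1+O(q^{-1/2}))$ by Weil's theorem. Applying Theorem
\ref{thm:main} to the bounded function $A\mapsto1/\#A$, we obtain a mean value
theorem for the regulator alone.

\begin{cor}
Let $D$ run over the monic irreducible polynomials of degree $2g+2$. Then
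\[
\sum_D R(D)=\Bigl(\sum_A\frac{\mu(A)}{\#A}+o(1)\Bigr)\frac{q^{3g+2}}{2g+2}.
\]
\end{cor}

\end{document}
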